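\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\CC{\mathbb C}\def\RR{\mathbb R}\def\HH{\mathbb H}\def\DD{\mathbb D}\def\ZZ{\mathbb Z}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fc{\mathfrak c}\def\fg{\mathfrak g}
\def\fh{\mathfrak h}\def\fk{\mathfrak k}\def\fm{\mathfrak m}\def\fn{\mathfrak n}
\def\fp{\mathfrak p}\def\fq{\mathfrak q}\def\ft{\mathfrak t}\def\fu{\mathfrak u}
\def\fgl{\mathfrak{gl}}\def\fsl{\mathfrak{sl}}\def\fso{\mathfrak{so}}\def\fsp{\mathfrak{sp}}
\def\A{\mathrm A}\def\R{\mathrm R}\def\Z{\mathrm Z}\def\U{\mathrm U}\def\Y{\mathrm Y}
\def\B{\mathcal B}\def\F{\mathcal F}\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cN{\mathcal N}
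\def\Kt{\widetilde K}\def\ot{\otimes}\def\op{\oplus}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\de{\delta}\def\ep{\varepsilon}
\def\la{\lambda}\def\om{\omega}\def\si{\sigma}\def\tta{\theta}
\def\le{\leqslant}\def\ge{\geqslant}
\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Twisted Yangians and Real Classical Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the characters of the finite-dimensional irreducible modules over the twisted Yangians of all symmetric pairs of classical type. To each pair we attach a series of real classical groups, and construct exact functors from the Harish-Chandra modules of their coverings to the modules over the twisted Yangian. These functors take principal series to tensor products, and irreducible modules to irreducible modules or zero. We prove that every finite-dimensional irreducible module arises in this way. The only restriction concerns the pairs $(\fso_n,\fso_{n-2}\op\fso_2)$, where the weights of $\fso_2$ must lie in $\frac12\ZZ$. The characters are then expressed through the local intersection cohomology of orbit closures in flag varieties, that is through Kazhdan--Lusztig--Vogan polynomials.
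\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

The subject of this article is a correspondence between two classes of representations. The first consists of the finite-dimensional modules over twisted Yangians. Let $\fa$ be a complex simple Lie algebra of classical type, let $\tta\ne1$ be an involution of $\fa$, and let $\fb$ be its fixed point subalgebra. The twisted Yangian $\B$ of this pair is a coideal subalgebra of the Yangian $\Y(\fa)$ of V.\,Drinfeld \cite{D}, and it contains $\U(\fb)$. There are seven series of such algebras. Types AI and AII are due to G.\,Olshanski \cite{O}, type AIII was studied by A.\,Molev and E.\,Ragoucy \cite{MR}, and types BDI, CI, CII, DIII by N.\,Guay and V.\,Regelskis \cite{GR}. We use the uniform definition from \cite{Ma,BR,Lu}, recalled in Section~1.

The second class consists of the Harish-Chandra modules of the groups
$$
O(m,\CC),\quad Sp(m,\CC),\quad U(p,q),\quad O(p,q),\quad O^*(2m),\quad Sp(p,q),\quad Sp(m,\RR)
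$$
and of their coverings. We will show that these seven series govern the seven series of twisted Yangians, in the order listed.

For the Yangians themselves, irreducible characters are given by formulas of Kazhdan--Lusztig type; see \cite{A} for $\Y(\fgl_n)$ and \cite{N1,V} for the simply laced types. S.\,Khoroshkin and M.\,Nazarov \cite{KN1} studied a functor from $\fgl_m$-modules to $\Y(\fgl_n)$-modules based on Howe duality. They showed that it converts parabolic induction into the tensor product, and linked it with the centralizer construction. Their later work \cite{KN2,KNV,KN3} realizes all finite-dimensional irreducible modules of type AII, and the non-spinor ones of type AI. In type AII a character formula can be extracted from it. For the other types, classifications by highest weights were obtained in \cite{MR,GRW}, only partially in types BDI and CII. A Drinfeld functor of type AIII was defined in \cite{CGM}. Certain families of modules have been constructed geometrically \cite{Li,N2,SY}; see \cite{SW} for multiplicity formulas in a quantum affine setting of type AIII. As far as we know, no general character formula was available in types AIII, BDI, CI, CII, DIII, or for the spinor modules of type AI.

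Let $G$ be a group from the series attached to $(\fa,\fb)$, and let $K$ be the complexification of its maximal compact subgroup. Then $K$ and $\fb$ act on a spinor module $S$, essentially as a dual pair in the sense of R.\,Howe \cite{H}. For a Harish-Chandra module $X$ of the appropriate covering of $G$ put
$$
\F(X)=(X\ot S)^K.
$$
Our Theorem \ref{hom} states that the action of $\fb$ on this space extends to $\B$, and that $\F$ takes principal series to tensor products. By Theorem \ref{irr}, if $X$ is irreducible then $\F(X)$ is irreducible or zero. The main results are Theorems \ref{all} and \ref{char}. The first shows that every finite-dimensional irreducible $\B$-module $L$, under the restriction stated below, has the form $\F(X)$, and specifies $X$. The second expresses the character of $L$ through the local intersection cohomology of closures of $K$-orbits in the flag variety. Conversely, every Harish-Chandra module considered here is detected by $\F$ once the rank of $\fa$ is large; see Corollaries \ref{mult} and \ref{conv}. So the full complexity of the character theory of these real groups is present in the twisted Yangians.

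Several ideas used below come from elsewhere. The plan of Sections 2 and 3 follows \cite{KN1,KN3}, with the Iwasawa decomposition in place of the triangular one. The closest precedent for the appearance of a real group is the work of E.\,Bodish and A.\,Kalmykov \cite{BK}, who matched the spinor $R$-matrices of $\fso_{2n}$ with the principal series intertwiners of $GL(m,\RR)$. Exchanging the Casimir operators of a dual pair is the mechanism of \cite{T,BK}. The passage from Harish-Chandra modules to algebras of $K$-invariants goes back to Harish-Chandra; see \cite{Le,LM}. Section 4 uses identities of H.\,Garland \cite{G} in the manner of the theory of Weyl modules \cite{CP2,CFS}.

Our results have the following limits. Exceptional Lie algebras are not treated. For $(\fso_n,\fso_{n-2}\op\fso_2)$ we cover only the modules whose $\fso_2$-weights lie in $\frac12\ZZ$. This matters for $n=7$ and $n\ge9$, since the other pairs of this form belong to other series as well. Finally, Theorem \ref{char} holds for all the coverings which occur, but we give no new algorithm for the intersection cohomology that it involves. For linear groups such algorithms are in \cite{LV1,ABV,LV2}, and for some non-linear ones in \cite{RT}.

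\section{Twisted Yangians}

Let $\DD$ be one of $\RR,\CC,\HH$. Put $d=\dim_\RR\DD$, and let $\DD^1$ be the group of elements of norm one. Let $W$ be a left $\DD$-module of dimension $n$ with a positive definite Hermitian form. The real part of the form makes $W$ a Euclidean space. Operators are $\DD$-linear unless stated otherwise. The symbol $\tr$ means the trace over $\RR$, and $(y,y')=\tr(yy')$. Real multilinear expressions are extended to complexifications by linearity. The scalars used to complexify are distinct from the elements of $\DD$.

Let $\tilde\fa$ be the complexified Lie algebra of skew-Hermitian operators on $W$. It is $\fso_n$, $\fgl_n$ or $\fsp_{2n}$. We assume that $\fa=[\tilde\fa,\tilde\fa]$ is simple. Fix an isometry $\tta_W$ of $W$ with $\tta_W^2=\pm1$, which is either $\DD$-linear or, for $\DD=\CC$, antilinear. Conjugation by $\tta_W$ is an involution $\tta$ of $\tilde\fa$, which we assume to be non-trivial on $\fa$. Let $\fa=\fb\op\fq$ be the decomposition into its eigenspaces for $1$ and $-1$. Let $\tilde\fb$ be its fixed point subalgebra in $\tilde\fa$. All classical symmetric pairs arise in this way:
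$$
\begin{array}{l|c|c|r|l|l|l}
&\DD&\tta_W&\tta_W^2&\fa&\fb&G\\ \hline
\text{AI}&\CC&\text{antilinear}&1&\fsl_n&\fso_n&O(m,\CC)\\
\text{AII}&\CC&\text{antilinear}&-1&\fsl_n&\fsp_n&Sp(m,\CC)\\
\text{AIII}&\CC&\text{linear}&-1&\fsl_n&\fsl_n\cap(\fgl_{n_+}\op\fgl_{n_-})&U(p,q)\\
\text{BDI}&\RR&\text{linear}&1&\fso_n&\fso_{n_+}\op\fso_{n_-}&O(p,q)\\
\text{DIII}&\RR&\text{linear}&-1&\fso_n&\fgl_{n/2}&Sp(m,\RR)\\
\text{CII}&\HH&\text{linear}&1&\fsp_{2n}&\fsp_{2n_+}\op\fsp_{2n_-}&Sp(p,q)\\
\text{CI}&\HH&\text{linear}&-1&\fsp_{2n}&\fgl_n&O^*(2m)
\end{array}
$$
Here $n_\pm$ are the dimensions of the eigenspaces $W_\pm$ of $\tta_W$. The last column, where $m=p+q$, is explained in Section 2. In type AI we take $n\ge3$, because $n=2$ falls under type AIII. The types AIII, DIII, CI will be called \emph{Hermitian}. For them $\tta_W\in\tilde\fb$, and the characters of $\fb$ are the multiples of $b\mapsto(\tta_W,b)$.

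Let $\Omega\in\fa\ot\fa$ and $\Omega_\fb\in\fb\ot\fb$ be the Casimir tensors of the form $(\ ,\ )$, and let $C\in\U(\fb)$ be the Casimir element. The Hopf algebra $\Y(\fa)$ is generated by $\fa$ and by elements $J(y)$ depending on $y\in\fa$ linearly and equivariantly, with
$$
\Delta J(y)=J(y)\ot1+1\ot J(y)+\tfrac12[y\ot1,\Omega].
$$
It is filtered by $\deg y=0$ and $\deg J(y)=1$, and $\gr\Y(\fa)=\U(\fa[t])$. For $z\in\CC$ it has an automorphism which fixes $\fa$ and takes $J(y)$ to $J(y)+zy$. The pull-back of a module $U$ through this automorphism is denoted by $U(z)$. See \cite{D} and \cite[Chapter 12]{CP1}.

The \emph{twisted Yangian} $\B\subset\Y(\fa)$ is generated by $\fb$ and by the elements
$$
B(y)=J(y)+\tfrac14[y,C]\quad\text{where}\quad y\in\fq .
$$
The invariance of $\Omega$ gives
\begin{equation}\label{cop}
\Delta B(y)=B(y)\ot1+1\ot B(y)+[y\ot1,\Omega_\fb],
\end{equation}
so $\B$ is a left coideal. We use two facts from \cite[Section 1.3]{Lu}; see also \cite{BR}. Firstly,
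\begin{equation}\label{pbw}
\gr\B=\U(\fa[t]^\tta)\quad\text{where}\quad\fa[t]^\tta=\fb[t^2]\op t\,\fq[t^2].
\end{equation}
Secondly, every left coideal subalgebra of $\Y(\fa)$ with the property \eqref{pbw} is isomorphic to $\B$, by a map which is the identity on $\fb$ if $\fb$ is semisimple. In \cite{Lu} these facts are stated for right coideals; the automorphism $J(y)\mapsto-J(y)$ exchanges the two conventions. The second fact identifies $\B$ with the algebras of \cite{O,MR,GR}, taken without their centres. Note that $\fa[t]^\tta$ is generated by $\fb$ and $t\fq$, because $[\fq,\fq]=\fb$ and $[\fb,\fq]=\fq$.

For a Euclidean space $E$ let $\Cl(E)$ be its complex Clifford algebra. For a skew operator $T$ on $E$ let $\ga(T)\in\Lambda^2E\subset\Cl(E)$ be the element with $[\ga(T),e]=Te$ for $e\in E$. By skew Howe duality \cite{H}, the algebra $\Cl(W)^{\DD^1}$ is generated by $\ga(\tilde\fa)$. We call its irreducible modules \emph{basic}. As $\fa$-modules they are the spinor modules of $\fso_n$, the exterior powers of $\CC^n$ for $\fsl_n$, and the trivial and fundamental modules of $\fsp_{2n}$. A spinor module of an orthogonal Lie algebra always means an irreducible one. Every basic module, and also the defining module of $\fso_n$, extends to $\Y(\fa)$ with all $J(y)$ acting as zero \cite{D}, \cite[Section 12.1]{CP1}. In particular there is a homomorphism
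\begin{equation}\label{ev}
\Y(\fa)\to\Cl(W)^{\DD^1}[z]:\quad y\mapsto\ga(y),\quad J(y)\mapsto z\ga(y).
\end{equation}

The only fundamental $\fa$-modules which are not basic are the $\fso_n$-modules $\Lambda^k=\Lambda^k\CC^n$ with $1\le k\le(n-3)/2$. The next lemma is well known, but we will need its proof.

\begin{lemma}\label{fund}
For such a $k$, let $U_1,U_2$ be spinor modules with $\Lambda^k\subset U_1\ot U_2$. If $z_1-z_2=(n-2k-2)/4$, then $\Lambda^k\op\Lambda^{k-2}\op\cdots$ is a $\Y(\fso_n)$-submodule of $U_1(z_1)\ot U_2(z_2)$.
\end{lemma}

\begin{proof}
The product $U_1\ot U_2$ is a direct summand of the irreducible module $\Lambda\,\CC^n$ of $\Cl(\RR^2\ot W)$. If $\kappa$ is the standard generator of rotations of $\RR^2$, then
\begin{equation}\label{rot}
\ga(\kappa\ot1)=\sqrt{-1}\,(n/2-j)\quad\text{on}\quad\Lambda^j.
\end{equation}
The operator $y\ot1+1\ot y$ preserves degrees in $\Lambda\,\CC^n$, while $y'=y\ot1-1\ot y$ changes them by $\pm2$. On $\Lambda^j$ the tensor $\Omega$ acts as $j(n-j)/4$ plus a constant. The part of $J(y)$ which changes degrees is $\frac12(z_1-z_2)y'+\frac14[y',\Omega]$. Its components $\Lambda^k\to\Lambda^{k+2}$ and $\Lambda^{n-k}\to\Lambda^{n-k-2}$ therefore vanish. Hence $J(y)$ preserves the sum of the $\fa$-isotypic components of $\Lambda^k,\Lambda^{k-2},\ldots$
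\end{proof}

For a fundamental weight $\om$ of $\fa$ let $\Phi_\om$ be the basic module of highest weight $\om$ if there is one, and otherwise the submodule from Lemma \ref{fund} with $z_2=0$. The weight $\om$ occurs in $\Phi_\om$ once, and all other weights are lower.

Call a $\fb$-module \emph{flat} if it extends to $\B$ with all $B(y)$ acting as zero. Flat modules will be regarded as $\B$-modules in this way. The trivial module is flat, by means of the counit.

\begin{lemma}\label{flat}
The following $\fb$-modules are flat.
\begin{enumerate}
\item[\rm(i)] In types {\rm AIII, BDI, CII}, any module on which $\fb$ acts through its restriction to $W_+$, or through its restriction to $W_-$.
\item[\rm(ii)] In the Hermitian types, all characters. In type {\rm CI}, also their products with the modules $\Lambda^k\CC^n$.
\item[\rm(iii)] In type {\rm AI}, the spinor modules.
\end{enumerate}
\end{lemma}

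\begin{proof}
Let $\mathrm I$ be the intersection of $\U(\fb)$ with the ideal of $\B$ generated by all $B(y)$. A module is flat if and only if $\mathrm I$ annihilates it. Let $N$ be flat, and let $U$ be a $\Y(\fa)$-module with $J(y)=0$. By \eqref{cop}, the element $B(y)$ acts on $U(z)\ot N$ as
$$
z\,y\ot1+[y\ot1,\Theta]\quad\text{where}\quad\Theta=\tfrac14\,C\ot1+\Omega_\fb .
$$
Suppose that $\Theta$ acts by a scalar on a $\fb$-submodule $N'\subset U\ot N$, and by a scalar on $(\fq\ot1)N'$. Then for a suitable $z$ all $B(y)$ annihilate $N'$, so $N'$ is flat.

(i) Let $\fb_+$ be the quotient of $\fb$ defined by restriction to $W_+$. Let $U=U_+\op U_-$ be the defining $\fa$-module. Take a flat finite-dimensional irreducible $\fb_+$-module $N$, and an irreducible $N'\subset U_+\ot N$. The element $C$ acts by scalars on $U_\pm$, $N$ and $N'$. On $U_-\ot N$ the tensor $\Omega_\fb$ is a scalar. So $N'$ is flat, and by induction all tensor powers of $U_+$ are flat. Their annihilators in $\U(\fb_+)$ have zero intersection. Hence $\mathrm I$ maps to zero in $\U(\fb_+)$. The same applies to $W_-$.

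(ii) Type AIII is covered by (i). Let $N$ be a flat character. In type CI let $U$ be the $k$th fundamental module, and $N'=\Lambda^k\CC^n\ot N$. Then $\fq\cdot\Lambda^k\CC^n$ lies in the kernel of the contraction on $\Lambda^{k-1}\CC^n\ot(\CC^n)^*$, which is irreducible over $\fb$. So $N'$ is flat. In type DIII take for $U$ the spinor module $\Lambda^{\rm even}\CC^{n/2}$, and $N'=\Lambda^0\ot N$. Here $\fq\cdot\Lambda^0=\Lambda^2$ is irreducible. With $k=n$ in type CI, both constructions add a fixed non-zero character to $N$. Thus infinitely many characters annihilate $\mathrm I$, and so all of them do.

(iii) The twisted Yangian of Olshanski has a homomorphism to $\U(\fso_n)$ which is the identity on $\fso_n$; see \cite{O} or \cite[Chapter 2]{M}. Hence a spinor module $N$ extends to $\B$. The $\fso_n$-module $\fq$ is irreducible of highest weight $(2,0,\ldots,0)$, and this is not a weight of $\End N$. So all $B(y)$ act as zero.
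\end{proof}

\section{Parabolic induction}

Let $V$ be a right $\DD$-module of dimension $m$ with a positive definite Hermitian form. Let $\tta_V$ be an isometry of $V$ of the same kind as $\tta_W$, linear or antilinear, and with the same square. The group
$$
G=\{\,g\in GL_\DD(V)\mid\tta_V\,g\,\tta_V^{-1}=(g^*)^{-1}\}
$$
is the one in the table. Let $\fg=\fk\op\fp$ be its complexified Lie algebra. Here $\fk$ is spanned by the skew-Hermitian operators commuting with $\tta_V$, and $\fp$ by the Hermitian operators anticommuting with $\tta_V$. Let $K$ be the complexification of the group of unitary elements of $G$. It is a product of full orthogonal, general linear or symplectic groups.

The map $\tta_V\ot\tta_W$ is an involution of the Euclidean space $V\ot_\DD W$. Let $E$ be its space of fixed points. The operators
$$
k\ot1,\quad1\ot b,\quad x\ot y\qquad(k\in\fk,\ b\in\tilde\fb,\ x\in\fp,\ y\in\fq)
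$$
are skew and preserve $E_\CC$, so we can apply $\ga$ to them. Let $S$ be the irreducible module of $\Cl(E)$ if $\dim E$ is even, and of the even part of $\Cl(E)$ otherwise. We identify $\End S$ with the respective algebra. The group $K$ acts on it by automorphisms.

Fix $c\in\CC$, arbitrary in the Hermitian types and zero in the others. Terms containing $c$ are to be omitted in the latter types. For $k\in\fk$ and $b\in\fb$ put
$$
\mu(k)=\ga(k\ot1)+c\,(\tta_V,k)\quad\text{and}\quad\psi(b)=\tfrac c2\,(\tta_W,b).
$$
Let $\Kt$ be the group of pairs $(g,s)\in K\times GL(S)$ such that $g$ acts on $\End S$ as conjugation by $s$. It is a central extension of $K$ by $\CC^\times$, and $\mu$ gives an equivariant splitting of its Lie algebra. By a \emph{$(\fg,\Kt)$-module} we mean a $\fg$-module $X$ with a compatible locally finite algebraic action of $\Kt$, such that the two actions of $\fk$ agree and each $s\in\CC^\times$ acts as $s^{-1}$. Those of finite length are the Harish-Chandra modules of a covering of $G$, with a fixed character of the kernel of the covering. The covering may be trivial, and for $c\ne0$ it may be infinite. The group $K$ acts on $X\ot S$, and the functor
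$$
\F:X\mapsto(X\ot S)^K
$$
is exact. Put $\R=\U(\fg)\ot\End S$, and let $\mathrm J$ be its left ideal generated by the elements $k\ot1+1\ot\mu(k)$. The algebra
$$
\A=(\R/\mathrm J)^K=\R^K/\mathrm J^K
$$
acts on $\F(X)$. Filter $\R$ by giving degree one to $\fp$, and degree zero to $\fk$ and $\End S$. Then
\begin{equation}\label{grA}
\gr\A=(\Sym\fp\ot\End S)^K
\end{equation}
is the algebra of $K$-equivariant polynomial maps $\fp\to\End S$. Using dual bases $x_\al$ and $x^\al$ of $\fp$, define for $y\in\fq$
$$
D(y)=\sum_\al x_\al\ot\ga(x^\al\ot y)\in\A.
$$
Our aim is to show that $B(y)$ can be mapped to $D(y)$. We start with a form of an identity of R.\,Parthasarathy \cite{P}. Let $C_\fk$ and $\widetilde C$ be the Casimir elements of $\fk$ and $\tilde\fb$.

\begin{lemma}\label{cas}
The element $\mu(C_\fk)+\ga(\widetilde C)+2c\,\ga(1\ot\tta_W)$ of\/ $\Cl(E)$ is a scalar.
\end{lemma}

\begin{proof}
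Let $W^\vee$ be the right $\DD$-module dual to $W$. Take the skew-Hermitian operators on $V\op W^\vee$ which commute with the sum of $\tta_V$ and the contragredient of $\tta_W$. Their complexified Lie algebra is $(\fk\op\tilde\fb)\op E_\CC$. This is a symmetric decomposition, and the trace form restricts to our forms on $\fk$ and $\tilde\fb$. In $\Cl(E)\cong\Lambda E_\CC$ the element $\ga(C_\fk)+\ga(\widetilde C)$ has components only in degrees $0$ and $4$. The second is proportional to the alternation of the form $([e_1,e_2],[e_3,e_4])$, which vanishes by the Jacobi identity. Finally, $\mu(C_\fk)$ differs from $\ga(C_\fk)+2c\,\ga(\tta_V\ot1)$ by a scalar, and in the Hermitian types $\tta_V\ot1=-1\ot\tta_W$ on $E$.
\end{proof}

Choose $v_1,\ldots,v_r\in V$, with $r$ maximal, so that the $2r$ vectors $v_i$ and $\tta_Vv_i$ are orthonormal. Let $V_i$ be the span of $v_i$ and $\tta_Vv_i$, and let $V_{r+1}$ be the orthogonal complement to $V_1\op\cdots\op V_r$. In types AIII, BDI, CII the operator $\tta_V$ is scalar on $V_{r+1}$. In types AI, CI we have $\dim V_{r+1}\le1$, and in types AII, DIII we have $V_{r+1}=0$. Accordingly $E=E_1\op\cdots\op E_{r+1}$. For $i\le r$ identify $W$ with $E_i$ by
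$$
w\mapsto(v_i\ot w+\tta_Vv_i\ot\tta_Ww)/\sqrt2 .
$$
A superscript $(i)$ will indicate the image in $\Cl(E_i)$ under $\ga$. It applies to $\tilde\fa$ for $i\le r$, and to $\tilde\fb$ for $i=r+1$. Elements with different superscripts commute.

Let $h_i\in\fp$ be the difference of the projections onto $v_i\DD$ and $(\tta_Vv_i)\DD$. Then
$$
(h_i,h_j)=2d\,\de_{ij},\qquad\ga(h_i\ot y)=y^{(i)},\qquad\ga(1\ot b)=b^{(1)}+\cdots+b^{(r+1)}.
$$
The $h_i$ span a Cartan subspace $\fh\subset\fp$. Let $\be_i$ be the dual basis. Declare positive the restricted roots of the form $\be_i$, $2\be_i$ and $\be_i\pm\be_j$ with $i<j$; we say that these \emph{begin at} $i$. Let $\fg=\fn\op\fh\op\fk$ be the Iwasawa decomposition, and $\rho$ the half-sum of the weights of $\fn$. The centralizer $M$ of $\fh$ in $K$ is the product of $r$ complexified copies of $\DD^1$ and of the group $K_{r+1}$ attached to $V_{r+1}$. Every factor contains $-1$, so that
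\begin{equation}\label{minv}
(\End S)^M=\bigl(\Cl(W)^{\DD^1}\bigr)^{\ot r}\ot\Cl(E_{r+1})^{K_{r+1}}.
\end{equation}

Identify $\U(\fh)$ with $\CC[z_1,\ldots,z_r]$ by setting $h_i=2d\,z_i+\rho(h_i)$. The space $\R/(\fn\R+\mathrm J)$ is a free left module of rank one over $\U(\fh)\ot\End S$, and $\A$ acts on it from the right. Hence the projection to this space is an algebra homomorphism
$$
\Pi:\A\to\CC[z_1,\ldots,z_r]\ot(\End S)^M.
$$
In terms of \eqref{grA}, the map $\gr\Pi$ is restriction to $\fh$. Since $K\fh$ is dense in $\fp$, the map $\Pi$ is injective.

\begin{proposition}\label{rad}
For any $y\in\fq$ we have
$$
\Pi(D(y))=\sum_{i=1}^r\Bigl(z_i\,y^{(i)}+\Bigl[\,y^{(i)},\ \tfrac14\,C^{(i)}+\sum_{j=i+1}^{r+1}\Omega_\fb^{(ij)}+\tfrac c2\,\tta_W^{(i)}\Bigr]\Bigr).
$$
\end{proposition}

\begin{proof}
Let $e$ run through a basis of real root vectors in $\fn$, orthonormal for the form $(e,e'^*)$. Put $p_e=(e+e^*)/\sqrt2$ and $k_e=(e-e^*)/\sqrt2$. The $p_e$ form an orthonormal basis of the complement to $\fh$ in $\fp$, while $(k_e,k_e)=-1$. If $e$ has weight $\be$, then
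$$
[h_i,k_e]=\be(h_i)\,p_e\quad\text{and}\quad[p_e,k_e]=-\frac1{2d}\sum_i\be(h_i)\,h_i .
$$
Since $p_e+k_e\in\fn$, we get
$$
\Pi(D(y))=\frac1{2d}\sum_ih_i\,y^{(i)}+\sum_e\ga(p_e\ot y)\,\mu(k_e).
$$
Write each product in the last sum as half the sum of a commutator and an anticommutator. The commutators contribute $-\sum_i\rho(h_i)y^{(i)}/2d$. If the weight $\be$ of $e$ begins at $i$, then the anticommutator equals $\be(h_i)^{-1}[y^{(i)},\mu(k_e)^2]$. Therefore
\begin{equation}\label{rad1}
\Pi(D(y))=\sum_i\bigl(z_i\,y^{(i)}+\tfrac12[y^{(i)},\Gamma_i]\bigr)\quad\text{where}\quad\Gamma_i=\sum_e\be(h_i)^{-1}\mu(k_e)^2,
\end{equation}
the last sum being over those $e$ whose weight $\be$ begins at $i$.

Let $\fk_i$ and $\fk_{\ge i}$ be the subalgebras of $\fk$ attached to $V_i$ and $V_i\op\cdots\op V_{r+1}$. Let $\fm_i$ be the centralizer of $h_i$ in $\fk_i$. Then $\fk_{\ge i}$ is the orthogonal sum of $\fk_{\ge i+1}$, of $\fm_i$, and of the span of the $k_e$ occurring in $\Gamma_i$. Likewise $\fk_i$ is the sum of $\fm_i$ and of the span of the $k_e$ with $\be=2\be_i$. Modulo elements commuting with $y^{(i)}$ we thus have
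$$
\Gamma_i\equiv-\mu(C_{\fk_{\ge i}})+\tfrac12\,\mu(C_{\fk_i})
\equiv\Bigl(C^{(i)}+2\sum_{j>i}\Omega_\fb^{(ij)}+2c\,\tta_W^{(i)}\Bigr)-\tfrac12\bigl(C^{(i)}+2c\,\tta_W^{(i)}\bigr).
$$
Here we applied Lemma \ref{cas} to the two subspaces of $V$. We also replaced $\tilde\fb$ by $\fb$, which is allowed because the centre of $\tilde\fa$ commutes with $y$. It remains to substitute into \eqref{rad1}.
\end{proof}

Let $\widetilde M\subset\Kt$ be the preimage of $M$. Let $\si$ be the dual of an irreducible $\widetilde M$-submodule of $S$. As $\si$ varies, $(\si\ot S)^M$ runs through all irreducible modules of the algebra \eqref{minv}. Write
$$
(\si\ot S)^M=U_1\ot\cdots\ot U_r\ot N,
$$
where the $U_i$ are basic and $N$ is an irreducible module of the last factor in \eqref{minv}. Let $b\in\fb$ act on $N$ as $b^{(r+1)}+\psi(b)$. For $\nu\in\fh^*$ let $I(\si,\nu)$ be the normalized principal series module. As a $\Kt$-module it is induced from $\si$. The evaluation map $I(\si,\nu)\to\si$ vanishes on $\fn\,I(\si,\nu)$, and turns the action of $h\in\fh$ into multiplication by $(\nu+\rho)(h)$.

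\begin{theorem}\label{hom}
{\rm(i)} There is a homomorphism $\varphi:\B\to\A$ such that
$$
\varphi(b)=1\ot\ga(1\ot b)+\psi(b)\quad\text{and}\quad\varphi(B(y))=D(y).
$$
Thus $\F$ is an exact functor from $(\fg,\Kt)$-modules to $\B$-modules.

{\rm(ii)} The module $N$ is flat, and for $z_i=\nu(h_i)/2d$ we have an equivalence of $\B$-modules
$$
\F(I(\si,\nu))\cong U_1(z_1)\ot\cdots\ot U_r(z_r)\ot N .
$$
\end{theorem}

\begin{proof}
Let $b\in\fb$ act on $\Cl(E_{r+1})$ by left multiplication by $b^{(r+1)}+\psi(b)$. This module is flat by Lemma \ref{flat}. Indeed, in types AIII, BDI, CII we have $E_{r+1}=V_{r+1}\ot W_\pm$, and $\psi$ factors through restriction to $W_\pm$. If $V_{r+1}=0$, the module is the character $\psi$. If $V_{r+1}$ is a line, the module is a sum of spinor modules in type AI, and a sum of exterior powers of $\CC^n$ twisted by characters in type CI.

So we have a homomorphism $\B\to\Cl(E_{r+1})$ annihilating all $B(y)$. Take the iterated coproduct $\B\to\Y(\fa)^{\ot r}\ot\B$. Apply this homomorphism to the last factor, and apply \eqref{ev} with $z=z_i$ to the $i$th factor. The composition takes $b$ to $\ga(1\ot b)+\psi(b)$. By \eqref{cop} and Proposition \ref{rad} it takes $B(y)$ to $\Pi(D(y))$. Hence its image lies in $\Pi(\A)$, and (i) follows from the injectivity of $\Pi$.

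By Frobenius reciprocity, evaluation identifies $\F(I(\si,\nu))$ with $(\si\ot S)^M$. The algebra $\A$ then acts through $\Pi$, specialized at $z_i=\nu(h_i)/2d$. Our description of $\Pi\circ\varphi$ now gives (ii).
\end{proof}

\noindent\textit{Remark.} Consider type DIII with $m=2$ and $c=0$, so that $G=SL(2,\RR)$. A spinor module is the sum of the $\fb$-modules $\Lambda^j\CC^{n/2}$ with $j$ of fixed parity. Put $w=n/4-j$. A direct calculation shows that the component of $B(y)$ from $\Lambda^j$ to $\Lambda^{j+2}$ is that of $y$, multiplied by $(\nu(h_1)+1-w)/2$. This is the usual coefficient of the operator lowering the weight $w$ in the principal series.

\section{Centralizer theorem}

Let $\Z\subset\A$ be the image of the algebra of $K$-invariant central elements of $\U(\fg)$. It lies in the centre of $\A$.

\begin{theorem}\label{gen}
The algebra $\A$ is generated by $\varphi(\B)$ and\/ $\Z$. It is a finitely generated\/ $\Z$-module.
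\end{theorem}

\begin{proof}
We first show that the algebra \eqref{grA} is generated by the scalar invariants $(\Sym\fp)^K$ and by the maps
\begin{equation}\label{chain}
x\mapsto\ga(x^k\ot y)\quad\text{where}\quad k\ge0,\quad y\in\tilde\fa,\quad\tta(y)=(-1)^ky.
\end{equation}
As $-1\in K$, we may replace $\End S$ by $\Cl(E)$, and then by its graded algebra $\Lambda E_\CC$. The $K$-module $V\ot_\RR\CC$ is a sum of defining modules of the factors of $K$ and of their duals. The module $\fp$ is a direct summand of its tensor square. We identify $E$ with the subspace of $V\ot_\RR W$ fixed by $\tta_V\ot\tta_W$ and by the maps $v\ot w\mapsto va^{-1}\ot aw$ with $a\in\DD^1$. Let $P$ be the orthogonal projection onto this subspace.

By the first fundamental theorem of invariant theory, $(\Sym\fp\ot\Lambda E_\CC)^K$ is spanned by complete contractions. Each is a product of connected contractions, and a connected one involves either no factor $E$ or exactly two. The former are scalar invariants. The latter are combinations of the skew parts of operators
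$$
P\,(a_0\,x\,a_1\cdots x\,a_k\ot u)\,P,
$$
where $u\in\End_\RR W$ and the $a_j\in\End_\RR V$ commute with $K$. By the double commutant theorem, the $a_j$ lie in the algebra generated by $\DD^1$ and $\tta_V$. Since $x$ commutes with $\DD^1$ and anticommutes with $\tta_V$, they can be moved to the left. The factor $P$ then lets us absorb them into $u$. This leaves $P(x^k\ot u)P$. Averaging over $\DD^1$ and over $\tta_V\ot\tta_W$, we may assume that $u$ is $\DD$-linear and $\tta_Wu\,\tta_W^{-1}=(-1)^ku$. Passing to the skew part makes $u$ skew-Hermitian. This proves the claim.

The symbols of $\varphi(b)-\psi(b)$ and $D(y)$ are maps \eqref{chain} with $k=0$ and $k=1$. Their commutators give all the maps \eqref{chain} with $y\in\fa$, because $\fb$ and $t\fq$ generate $\fa[t]^\tta$.

The group $K$ realizes all signed permutations of $h_1,\ldots,h_r$. Restriction to $\fh$ then shows that $(\Sym\fp)^K$ is generated by the functions $\tr x^{2k}$. These extend to $G$-invariant polynomials on $\fg$, and so they are symbols of elements of $\Z$.

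There remain the maps \eqref{chain} for $\DD=\CC$, where $y$ is multiplication by the imaginary unit $\mathbf i\in\DD$. The parity condition on $k$ says that $\mathbf i\,x^k\in\fk$. Consider the $G$-invariant polynomial $\tr(\mathbf i\,(x+x')^{k+1})$ on $\fg$, where $x\in\fp$ and $x'\in\fk$. Its part of degree zero in $x'$ vanishes, and its part of degree one is $(k+1)(\mathbf i\,x^k,x')$. Symmetrization therefore gives an element of $\Z$ of degree at most $k$. Its symbol of degree $k$ is $-(k+1)\ga(\mathbf i\,x^k\ot1)$ plus a scalar invariant. Since $\mathbf i\,x^k\ot1=x^k\ot\mathbf i$, the first assertion follows. The second holds because \eqref{grA} is a finitely generated module over $(\Sym\fp)^K\subset\gr\Z$.
\end{proof}

\begin{theorem}\label{irr}
Let $X$ be an irreducible $(\fg,\Kt)$-module. Then $\F(X)$ is either zero or a finite-dimensional irreducible $\B$-module. In the second case $X$ is determined by this $\B$-module together with the character by which\/ $\Z$ acts on it.
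\end{theorem}

\begin{proof}
The space $X\ot S$ has no proper non-zero $K$-stable $\R$-submodules. So $\R f=X\ot S$ for any non-zero $f\in\F(X)$. Averaging over $K$ gives $\A f=\F(X)$. Thus $\F(X)$ is an irreducible $\A$-module, and $\Z$ acts on it by scalars. By Theorem \ref{gen} it is finite-dimensional and irreducible over $\B$, and the given data determine it as an $\A$-module.

The equivariant $\R$-module $(\R/\mathrm J)\ot_\A\F(X)$ is generated by its space of $K$-invariants, which is $\F(X)$. Hence its proper submodules have no invariants, and it has a unique irreducible quotient. That quotient is $X\ot S$.
\end{proof}

The exactness of $\F$ now gives

\begin{corollary}\label{mult}
Let $X$ be a $(\fg,\Kt)$-module of finite length on which the $K$-invariant central elements of\/ $\U(\fg)$ act by scalars. Let $X'$ be a composition factor of $X$ with $\F(X')\ne0$. Then $[\,\F(X):\F(X')\,]=[\,X:X'\,]$.
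\end{corollary}

Put $E'=E_\CC$ if $\dim E$ is even, and $E'=E_\CC\ot\det E_\CC$ otherwise. Replacing $W$ by the sum of $2j+1$ copies of itself replaces $S$ by $S\ot(\Lambda E')^{\ot j}$. This does not change the category of $(\fg,\Kt)$-modules. If $\dim E$ is odd and $X$ is irreducible, then $-1\in K$ acts on $X\ot S$ by a sign. In the next statement we take that sign to be $1$, which can be achieved by tensoring $X$ with $\det E_\CC$.

\begin{corollary}\label{conv}
For any irreducible $X$ we have $\F(X)\ne0$ once $j$ is large enough.
\end{corollary}

\begin{proof}
Since $\tta\ne1$, every non-zero $\tta_V$-stable subspace of $V$ contributes a non-zero subspace of $E$. So $K$ acts on $E$ faithfully. Then $E'$ is a faithful self-dual module of $K$, or of $K/\{\pm1\}$ if $\dim E$ is odd. Any irreducible module of this group occurs in some tensor power of $E'$, and hence in $(\Lambda E')^{\ot j}$ for all large $j$. Apply this to the dual of an irreducible $K$-submodule of $X\ot S$.
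\end{proof}

\section{Extremal weights}

Let $L$ be a finite-dimensional irreducible $\B$-module. From now on we impose the condition
\begin{equation}\label{int}
\text{in type BDI with $n_+=2$ or $n_-=2$, the weights of $\fso_2$ on $L$ lie in $\tfrac12\ZZ$.}
\end{equation}
Here the defining module of $\fso_2$ has weights $\pm1$. We will find $L$ in a tensor product, without using any classification. The point is to choose the positive roots after $L$ is given.

Let $\ft$ be a Cartan subalgebra of $\fb$. Its centralizer $\fc$ is a $\tta$-stable Cartan subalgebra of $\fa$, and no root vanishes on $\ft$. Let $\mathsf P\subset\ft^*$ be the restriction of the weight lattice of $\fa$. Its real span carries the standard Euclidean norm. The module $L$ is a direct sum of $\ft$-weight spaces, whose weights lie in one coset of $\mathsf P$. There are two cases.

\smallskip
\emph{Case 1.} The coset contains a character $\xi$ of $\fb$, with $\xi=0$ unless the type is Hermitian. This always happens in types AII and CII, where $\mathsf P$ is the weight lattice of $\fb$. It also always happens in the Hermitian types, where $\fb$ is a Levi factor of a maximal parabolic subalgebra. Choose a weight $\la$ of $L$ for which $\la^\circ=\la-\xi$ has maximal norm.

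\emph{Case 2.} Otherwise the type is AI or BDI. Use the standard coordinates $\ep_1,\ldots,\ep_s$ on $\ft$. In type AI we have $\mathsf P=\ZZ^s$, and all coordinates of the weights of $L$ lie in $\frac12+\ZZ$. In type BDI we have $\mathsf P=\ZZ^s\cup(\frac12+\ZZ)^s$. By \eqref{int}, the coordinates belonging to one summand of $\fb$ are then integers, those belonging to the other lie in $\frac12+\ZZ$, and $n_\pm\ge2$. Choose a weight $\la$ of $L$ of maximal norm, and put $\la^\circ=\la$.

\smallskip
In both cases take a regular real element $\eta\in\ft$ close to the vector dual to $\la^\circ$. Then $\la(\eta)>\la'(\eta)$ for every other weight $\la'$ of $L$. Declare a root $\al$ of $\fa$ positive if $\al(\eta)>0$. This positive system is $\tta$-stable, and $\la^\circ$ is dominant for it. Let $\al_i$ and $\om_i$ be the simple roots and fundamental weights. Choose Chevalley generators $e_i,f_i,\al_i^\vee$ with $\tta(e_i)=e_{\tta i}$ whenever $\tta i\ne i$.

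For each $\tta$-orbit $O$ of simple roots fix $i\in O$, and put
$$
\al_O=\al_i|_\ft,\qquad\om_O=\om_i|_\ft,\qquad\Phi_O=\Phi_{\om_i},\qquad H_O=\sum_{j\in O}\al_j^\vee .
$$
The $\om_O$ and the $H_O$ are dual bases of $\ft^*$ and $\ft$. Put $\de_O=2\al_O$ if $O$ consists of two adjacent nodes, and $\de_O=\al_O$ otherwise. Then $\de_O(H_O)=2$, and $H_O$ is proportional to the vector dual to $\de_O$.

\begin{lemma}\label{base}
There is a flat irreducible $\fb$-module $N$, of highest weight $\xi$, such that $\la-\xi\in\mathsf P$ and for every $O$:
\begin{enumerate}
\item[\rm(i)] the integer $l_O=(\la-\xi)(H_O)$ satisfies $l_O+1>\la^\circ(H_O)$, so that $l_O\ge0$;
\item[\rm(ii)] if\/ $\xi-j\al_O$ is a weight of $N$, then $j\al_O(H_O)\le1$.
\end{enumerate}
In Case 1 it is the character $\xi$. In Case 2 it is a spinor module of\/ $\fso_n$ in type {\rm AI}, and of one of\/ $\fso_{n_\pm}$ in type {\rm BDI}.
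\end{lemma}

\begin{proof}
These modules are flat by Lemma \ref{flat}. Case 1 is clear. In Case 2, after a signed permutation of the coordinates, the $\al_O$ are $\ep_1-\ep_2,\ldots,\ep_{s-1}-\ep_s$ and one more. The last one is $\ep_s$ or $2\ep_s$ in type AI, and $\ep_s$ or $\ep_{s-1}+\ep_s$ in type BDI. In type AI take $\xi=(\frac12,\ldots,\frac12)$. In type BDI take the summand of $\fb$ to which $\ep_s$ does \emph{not} belong, and let $\xi$ be half the sum of its coordinates. Then $\la-\xi\in\mathsf P$ and $\xi(H_O)\in\{0,\pm\frac12\}$, which gives (i).

The weights of $N$ are obtained from $\xi$ by changing signs of coordinates. Hence $\xi-j\al_O$ with $j>0$ is a weight only in type AI with $\al_O=\ep_s$ and $j=1$. There $\al_O(H_O)=1$, which gives (ii).
\end{proof}

Take variables $z_{O,1},\ldots,z_{O,l_O}$ for each $O$, and write $z$ for all of them. Fix any order of the factors in the $\B$-module
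\begin{equation}\label{Tz}
T(z)=\Bigl(\,\bigotimes_O\,\bigotimes_{j=1}^{l_O}\Phi_O(z_{O,j})\Bigr)\ot N .
\end{equation}
The weight $\la=\xi+\sum_Ol_O\,\om_O$ occurs in $T(z)$ once. All other weights are obtained from it by subtracting sums of the $\al_O$.

\begin{lemma}\label{string}
For $k>l_O$ the weight $\la-k\de_O$ occurs neither in $L$ nor in $T(z)$.
\end{lemma}

\begin{proof}
We have $|\la^\circ-k\de_O|^2-|\la^\circ|^2=k\,|\de_O|^2\,(k-\la^\circ(H_O))>0$, which settles the case of $L$.

The $\al_O$ are linearly independent. So a weight $\la-k\de_O$ of $T(z)$ can come only from weights in $\xi-\ZZ\al_O$ of $N$, and from weights in $\la-\xi-\ZZ\al_O$ of the bracketed factor. The latter weight spaces form a finite-dimensional module over the subalgebra generated by the $e_j,f_j$ with $j\in O$. That subalgebra contains an $\fsl_2$-triple with neutral element $H_O$. The eigenvalues of $H_O$ on this module are at most $l_O$, hence at least $-l_O$. By Lemma \ref{base}(ii) the total eigenvalue is at least $\xi(H_O)-l_O-1$. But $(\la-k\de_O)(H_O)\le\xi(H_O)-l_O-2$.
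\end{proof}

\begin{proposition}\label{sub}
For some value of $z$, the module $L$ is the composition factor of\/ $T(z)$ which contains the weight $\la$.
\end{proposition}

\begin{proof}
Let $\B_\be$ be the weight spaces of $\B$ for the adjoint action of $\ft$. Let $\cH$ be the quotient of $\B_0$ by the two-sided ideal generated by
$$
h-\la(h)\ \ \text{for}\ h\in\ft,\qquad\B_{-\be}\,\B_\be\ \ \text{for}\ \be(\eta)>0,\qquad\B_{k\de_O}\B_{-k\de_O}\ \ \text{for}\ k>l_O .
$$
By Lemma \ref{string}, the algebra $\cH$ acts on the subspaces of weight $\la$ in $L$ and in $T(z)$. The second subspace is a line, so we get a homomorphism $\pi:\cH\to\CC[z]$. It preserves filtrations when each variable has degree one. We will prove that $\pi$ is injective, and that $\CC[z]$ is finite over its image.

For $k\ge1$ put
$$
P_{O,k}=\al_i^\vee t^{2k}\ \ \text{if}\ O=\{i\},\qquad P_{O,k}=(\al_i^\vee+(-1)^k\al_{\tta i}^\vee)\,t^k\ \ \text{otherwise}.
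$$
Together with $\ft$, these elements span $\fc[t]^\tta$. By \eqref{pbw} and the first two families of relations, $\gr\cH$ is a quotient of the polynomial algebra in the $P_{O,k}$. Define other generators of that algebra by
$$
\sum_{k\ge0}\Lambda_{O,k}\,u^k=\exp\sum_{k\ge1}(-1)^{k-1}P_{O,k}\,u^k/k .
$$

We claim that $\Lambda_{O,k}$ vanishes in $\gr\cH$ for $k>l_O$. Define $x^+,x^-\in\fa[t]^\tta$ as follows:
$$
\begin{array}{l|l|l}
O&x^+&x^-\\ \hline
\{i\},\ \ \tta(e_i)=e_i&e_i\,t^2&f_i\\
\{i\},\ \ \tta(e_i)=-e_i&e_i\,t&f_i\,t\\
\text{two orthogonal nodes}&(e_i-e_{\tta i})\,t&f_i+f_{\tta i}\\
\text{two adjacent nodes}&[e_i,e_{\tta i}]\,t&f_i+f_{\tta i}
\end{array}
$$
For formal variables $u,v$ take the Gauss decomposition of $\exp(ux^+)\exp(vx^-)$ into lower, diagonal and upper factors. It can be computed with matrices of size two or three. The logarithm of the diagonal factor equals $\al_i^\vee\log(1+uvt^2)$ in the first two cases. In the last two it equals
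$$
\al_i^\vee\log(1+wt)+\al_{\tta i}^\vee\log(1-wt),
$$
with $w=uv$ and $w=uv^2/2$ respectively. The diagonal factor is the image of our product under the Harish-Chandra projection to $\U(\fc[t]^\tta)$. Hence $\Lambda_{O,k}$ is a non-zero multiple of the projection of $(x^+)^k(x^-)^k$, or of $(x^+)^k(x^-)^{2k}$ in the last case. In each case the two powers have weights $k\de_O$ and $-k\de_O$. Lifting them to elements of $\B$ of the same weights proves the claim.

Thus $\gr\cH$ is generated by the $\Lambda_{O,k}$ with $1\le k\le l_O$. An element of $\B$ with symbol $yt^k$, where $k\ge1$, acts on \eqref{Tz} as $\sum z_{O,j}^k\,y^{(O,j)}$ plus terms of lower degree in $z$. So $\gr\pi$ takes $P_{O,k}$ to the $k$th power sum of the $z_{O,j}^2$ if $|O|=1$, and of the $z_{O,j}$ otherwise. It therefore takes the $\Lambda_{O,k}$ to the corresponding elementary symmetric polynomials. For $1\le k\le l_O$ these are algebraically independent, and $\CC[z]$ is finite over the subalgebra they generate. This proves both properties for $\gr\pi$, and hence for $\pi$.

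In particular $\cH$ is commutative, so it has an eigenvector of weight $\la$ in $L$. By the lying-over theorem, the eigenvalue $\zeta:\B_0\to\CC$ is the specialization of $\pi$ at some $z$. Take the quotient of $\B$ by the left ideal generated by $\ker\zeta$ and all $\B_\be$ with $\be(\eta)>0$. Its subspace of weight $\la$ is spanned by the generator, so it has a unique irreducible quotient. It maps onto $L$, and also onto the submodule of $T(z)$ generated by the line of weight $\la$. So $L$ is a quotient of that submodule.
\end{proof}

Let us realize \eqref{Tz} as $\F(I)$ for an induced module $I$. Replace each non-basic factor $\Phi_O$ by the product of two spinor modules from Lemma \ref{fund}. Let $r$ be the resulting number of basic factors. In Case 1 take $V_{r+1}=0$, and choose $c$ so that $\psi=\xi$. In Case 2 let $V_{r+1}$ be a line. In type BDI choose the sign of $\tta_V$ on this line so that $E_{r+1}$ is the eigenspace of $\tta_W$ used in Lemma \ref{base}. Thus $G$ is one of the groups
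\begin{equation}\label{list}
\begin{gathered}
O(2r,\CC),\quad O(2r+1,\CC),\quad Sp(2r,\CC),\quad U(r,r),\quad O(r,r),\\
O(r+1,r),\quad O(r,r+1),\quad Sp(2r,\RR),\quad Sp(r,r),\quad O^*(4r).
\end{gathered}
\end{equation}
Theorem \ref{hom} provides $\si$ and $\nu$ with $T(z)\subset\F(I(\si,\nu))$. If all factors $\Phi_O$ are basic, this is an equality, and we put $I=I(\si,\nu)$.

Otherwise $\DD=\RR$. A non-basic factor $\Lambda^k\op\Lambda^{k-2}\op\cdots$ occupies two indices $i,i+1$, and $\nu(h_i-h_{i+1})=w-1$ where $w=n/2-k$. Induce in stages, through the parabolic subgroup whose Levi factor has a block $GL(2,\RR)$ for each such pair of indices. In the principal series of the covering of this Levi factor, the rotation generator $\kappa$ of the block has weights in $\pm w+2\ZZ$. The weights $\pm w,\pm(w+2),\ldots$ span a submodule; this is the usual embedding of the discrete series. Let $I\subset I(\si,\nu)$ be induced from the intersection of these submodules. On the invariants in the tensor product with $S$, the element $\kappa$ acts as $-\ga(\kappa\ot1)$. Hence Frobenius reciprocity and \eqref{rot} give $\F(I)=T(z)$.

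The proof of Theorem \ref{gen} shows that $(\End S)^K$ is generated by $\ga(1\ot\tilde\fb)$. So we have the Howe decomposition $S=\bigoplus_\tau\tau^*\ot S_\tau$, where the $\tau$ are irreducible $\Kt$-modules and the $S_\tau$ are distinct irreducible $\tilde\fb$-modules. We twist the action of $\fb$ on $S$ by $\psi$. Then for every $X$
\begin{equation}\label{branch}
\F(X)=\bigoplus_\tau\Hom_{\Kt}(\tau,X)\ot S_\tau
\end{equation}
as a $\fb$-module. The weight $\la$ occurs in $\F(I)$ once. Hence $I$ contains exactly one $\tau$ for which $S_\tau$ has the highest weight $\la$, and contains it once.

\begin{theorem}\label{all}
Let $L$ be any finite-dimensional irreducible $\B$-module satisfying \eqref{int}. Then $L\cong\F(X)$ for an irreducible Harish-Chandra module $X$ of a covering of one of the groups \eqref{list}. Namely, $X$ is the irreducible subquotient of the induced module $I$ which contains the $\Kt$-type $\tau$.
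\end{theorem}

\begin{proof}
By exactness and \eqref{branch}, the module $\F(X)$ is a subquotient of $T(z)$ containing the weight $\la$. It is irreducible by Theorem \ref{irr}. So it is $L$, by Proposition \ref{sub}.
\end{proof}

\section{Character formula}

Let $X$ be an irreducible $(\fg,\Kt)$-module. Choose a character of the centre of $\U(\fg)$ which occurs in $X$. Let $X'\subset X$ be its eigenspace, and $K'\subset K$ its stabilizer. Then $K'=K$, except that $K'$ may have index two when $G$ is an orthogonal group and $m$ is even. The module $X'$ is irreducible for $\fg$ and the preimage $\Kt'$ of $K'$, and $X$ is induced from it. Hence $\F(X)=(X'\ot S)^{K'}$.

Represent the chosen character by the weight whose real part is dominant, and whose imaginary part is dominant for the roots orthogonal to the real part. This weight is unique, so it is fixed by $K'$. Let $\mathcal D$ be the corresponding sheaf of twisted differential operators on the flag variety $\mathrm{Fl}$ of $\fg$. We use the following form of the theorem of A.\,Beilinson and J.\,Bernstein \cite{BB}; see also \cite{HMSW}. There is a unique irreducible $\Kt'$-equivariant $\mathcal D$-module $\cL$ with $\Gamma(\mathrm{Fl},\cL)=X'$, and its higher cohomology vanishes. The group $K'$ has finitely many orbits on $\mathrm{Fl}$, and $\cL$ is the minimal extension of an irreducible equivariant twisted connection on one of them.

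Choose a point in each orbit $Q$. Let $T_Q$ be a Levi factor of its stabilizer in $K'$, and let $\fu_Q$ be the Lie algebra of the unipotent radical of the stabilizer. Let $\cN_Q$ be the normal space to $Q$ at this point. Away from the boundary of $Q$, the local cohomology sheaf $\cH_Q^i(\cL)$ is a holonomic $\mathcal D$-module supported on $Q$. Its sections annihilated by the ideal of $Q$ form an equivariant vector bundle on $Q$. Denote the fibre of this bundle at our point by $\mathsf H_Q^i(X)$.

Up to the factor $\det\cN_Q$ and a shift of degree, the Riemann--Hilbert correspondence identifies the spaces $\mathsf H_Q^i(X)$ with the costalks along $Q$ of the twisted intersection cohomology complex attached to $X$. The multiplicities of the irreducible modules of the stabilizer in them are the coefficients of the Kazhdan--Lusztig--Vogan polynomials \cite{LV1}. For non-linear coverings we take this as the definition of those polynomials.

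Below, $\ch$ denotes the character of a $\fb$-module. On the right hand side $b\in\fb$ acts only on $S$, as $\ga(1\ot b)+\psi(b)$.

\begin{theorem}\label{char}
Let $L$ be any finite-dimensional irreducible $\B$-module satisfying \eqref{int}, and let $X$ be as in Theorem \ref{all}. Then
$$
\ch L=\sum_Q\ \sum_{i,j,k\ge0}(-1)^{i+j}\,\ch\bigl(\mathsf H_Q^i(X)\ot\Lambda^j\fu_Q^*\ot\Sym^k\cN_Q\ot S\bigr)^{T_Q}.
$$
Only finitely many summands are non-zero.
\end{theorem}

\begin{proof}
Let $\fn_Q$ be the nilradical of the Borel subalgebra at the chosen point of $Q$. Then $\cN_Q^*=\fp\cap\fn_Q$. This Borel subalgebra contains a Cartan subalgebra stable under the Cartan involution. Take the half-sum of its positive coroots, and add the image of that element under the involution. The result is a semisimple element of the Lie algebra of the stabilizer, and all its eigenvalues on $\fp\cap\fn_Q$ are positive. After conjugation it lies in the Lie algebra of $T_Q$. Hence the summands vanish for large $k$.

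By Theorem \ref{all} and the vanishing of higher cohomology, $\ch L$ is the Euler characteristic of $(H^\bullet(\mathrm{Fl},\cL)\ot S)^{K'}$. We compute it by filtering $\mathrm{Fl}$ by closed unions of orbits. An orbit $Q$ contributes the Euler characteristics of $(H^\bullet(Q,\cH_Q^i(\cL))\ot S)^{K'}$, with the signs $(-1)^i$.

Filter $\cH_Q^i(\cL)$ by the annihilators of the powers of the ideal of $Q$. By Kashiwara's equivalence, the successive quotients are the equivariant vector bundles with fibres $F=\mathsf H_Q^i(X)\ot\Sym^k\cN_Q$. Let $\mathcal V$ be such a bundle. Frobenius reciprocity identifies $(H^j(Q,\mathcal V)\ot S)^{K'}$ with the rational cohomology of the stabilizer with coefficients in $F\ot S$, that is with $H^j(\fu_Q,F\ot S)^{T_Q}$. This is the cohomology of the finite-dimensional complex $(\Lambda^\bullet\fu_Q^*\ot F\ot S)^{T_Q}$. The complex is zero for large $k$, and cohomology commutes with direct limits. So all the Euler characteristics above are defined and additive. All our identifications commute with the action of $\fb$ on $S$, and the formula follows.
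\end{proof}

\noindent\textit{Remark.} In type AII, and for the spinor modules of type AI, the group $G$ is $Sp(2r,\CC)$ or $O(2r+1,\CC)$. The orbits then correspond to Schubert cells, and the formula involves the ordinary Kazhdan--Lusztig polynomials of integral Weyl groups. In every type, Corollary \ref{mult} also identifies the composition multiplicities of the tensor product \eqref{Tz} with those of the induced module $I$.

\end{document}
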